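\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sO}{\mathscr O}
\newcommand{\sI}{\mathscr I}
\newcommand{\sL}{\mathscr L}
\newcommand{\sG}{\mathscr G}
\newcommand{\sN}{\mathscr N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
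\newcommand{\DB}[1]{\underline{\Omega}^0_{#1}}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nklt}{Nklt}

\begin{document}

\title{Analytic log canonical centers are Du~Bois}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\Delta)$ be a log canonical pair, where $X$ is a complex analytic
space or an excellent $\bQ$-scheme with a dualizing complex. We prove that
$X$ and all unions of log canonical centers have Du~Bois singularities. We
prove the same for unions of log canonical centers of a log canonical
plurisubharmonic function on a complex manifold, as predicted by Kim and
Koll\'ar, and more generally on a log terminal space. The proofs rest on a
splitting theorem for the strata of a normal crossing pair, and do not use
the minimal model program.
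\end{abstract}

\subjclass[2020]{14B05, 14F18, 32S35, 32U05}
\keywords{Du Bois singularities, log canonical centers, plurisubharmonic
functions, excellent schemes}
\maketitle

\section{Introduction}

Log canonical singularities need not be rational or even Cohen--Macaulay.
On algebraic varieties, the substitute for rationality is the theorem of
Koll\'ar and Kov\'acs \cite{KK10}: a log canonical variety, and every union
of its log canonical centers, has Du~Bois (or DB) singularities. This is
what keeps the cohomology of the structure sheaf constant in stable
families.

Log canonical singularities also occur on complex analytic spaces, and as
singularities of plurisubharmonic (psh) functions. A psh function $\varphi$
on a manifold is called log canonical if $e^{-2c\varphi}$ is locally
integrable for all $0\le c<1$. Kim and Koll\'ar \cite{KiK} defined the log
canonical centers of such a function and proved that its multiplier ideal
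defines a reduced, seminormal subspace. They predicted that the Du~Bois
property holds in this analytic setting too, and recorded Fujino's
observation that the known proofs depend on projective methods
\cite[Remark~1.7]{KiK}. They also raised the problem of allowing a singular
ambient space \cite[Remark~1.6]{KiK}. We confirm their prediction, and we
allow singular spaces.

\begin{mainthm}[Corollaries \ref{cor.lc} and \ref{cor.psh}]
Let $(X,\Delta)$ be a log canonical pair, where $X$ is a normal complex
analytic space or a normal excellent $\bQ$-scheme with a dualizing complex.
\begin{itemize}
\item[(i)] $X$ and every union of log canonical centers of $(X,\Delta)$
have DB singularities.
\end{itemize}
Suppose in addition that $X$ is analytic, $\Delta$ is a $\bQ$-divisor, and
$\varphi$ is a quasi-psh function such that $(X,\Delta,\varphi)$ is log
canonical.
\begin{itemize}
\item[(ii)] The multiplier ideal $\cJ(X,\Delta,\varphi)$ defines a reduced
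subspace with DB singularities.
\item[(iii)] If $(X,\Delta)$ is klt, then every union of log canonical
centers of $(X,\Delta,\varphi)$ has DB singularities.
\end{itemize}
\end{mainthm}

Our proof of (i) also covers analytic semi-log canonical and quasi-log
canonical pairs. Consequently the numbers $h^i(\sO)$ are invariant under
small deformations of a compact K\"ahler semi-log canonical space; see
Corollaries \ref{cor.slc} and \ref{cor.family}.

For varieties, (i) was extended to quasi-log canonical pairs by Fujino and
Liu \cite{FL}, and Park \cite{Park} gave a proof that log canonical
singularities are DB by means of mixed Hodge modules. Beyond varieties,
Murayama \cite{Mur} developed the theory of the Du~Bois complex on excellent
schemes, and used Noetherian approximation to extend the Ambro--Fujino
vanishing theorems to them. Godfrey and Murayama \cite[Theorem~C]{GM}
extended the injectivity theorem of Kov\'acs and Schwede \cite{KSa,KSb} to
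Noetherian local $\bQ$-algebras whose punctured spectrum is DB.

Our main new ingredient is Proposition \ref{prop.split}. Given a stratum
$T$ on a log resolution, it says that the adjoint sections on $T$ which
extend, with prescribed vanishing, to the whole resolution form a direct
summand of the derived pushforward from $T$. This lets us build a union of
log canonical centers one stratum at a time, with a DB pair at each step.
The proposition involves only a normal crossing pair, and not the singular
space below it. It can therefore be carried to complete local rings by
Popescu's theorem. The same approximation removes the hypothesis on the
punctured spectrum from the injectivity theorem, for reduced
quasi-excellent rings; see Theorem \ref{thm.inj}. The statements on psh
functions then follow from Nadel vanishing and strong openness.

\section{Preliminaries on DB pairs}

All schemes are separated, Noetherian and quasi-excellent $\bQ$-schemes. A
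\emph{pair} $(X,\Sigma)$ consists of a scheme and a closed subscheme, which
may be empty. It is \emph{reduced} if both are reduced. A morphism of pairs
$f:(Y,T)\to(X,\Sigma)$ is a morphism with $f(T)\subseteq\Sigma$. Closed
subsets carry their reduced structure, and on an affine scheme we identify
complexes of sheaves with complexes of modules.

The complex $\DB X$ is the derived pushforward of the structure sheaf from
the h-topology to the Zariski topology. Equivalently, it is the derived
pushforward of the structure sheaf of a hyperresolution. For a pair there
is an exact triangle
\[
\DB{X,\Sigma}\to\DB X\to\DB\Sigma\xrightarrow{+1}.
\]
We use the following standard properties, for which we refer to
\cite[Section~2]{GM} and \cite{Mur}.

\begin{lemma}\label{lem.basic}
The complex $\DB{X,\Sigma}$ has bounded coherent cohomology and depends
only on $X_{\rm red}$ and $\Sigma_{\rm red}$. Moreover:
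\begin{itemize}
\item[(i)] A morphism of pairs $f:(Y,T)\to(X,\Sigma)$, not necessarily of
finite type, functorially induces $\DB{X,\Sigma}\to Rf_*\DB{Y,T}$. For
reduced pairs this is compatible with the natural maps
$\sI_\Sigma\to\DB{X,\Sigma}$.
\item[(ii)] If $X$ is regular and $\Sigma$ is empty or a simple normal
crossing divisor, then $\sI_\Sigma\simeq\DB{X,\Sigma}$.
\item[(iii)] If $f:Y\to X$ is proper and is an isomorphism over
$X\setminus\Sigma$, then $\DB{X,\Sigma}\simeq Rf_*\DB{Y,f^{-1}\Sigma}$.
\item[(iv)] Formation of $\DB{X,\Sigma}$ commutes with regular base change,
such as localization and completion.
\end{itemize}
\end{lemma}

\begin{definition}[\cite{Kov11}]
A reduced pair $(X,\Sigma)$ is a \emph{DB pair} if
$\sI_\Sigma\to\DB{X,\Sigma}$ is a quasi-isomorphism. The scheme $X$ is
\emph{DB} if $(X,\emptyset)$ is a DB pair.
\end{definition}

By the triangle above, if two of $X$, $\Sigma$ and $(X,\Sigma)$ are DB,
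then so is the third.

The same definitions apply to a complex analytic space $X$ \cite{GN,Mur}.
The rings $\sO_{X,x}$ are excellent and have dualizing complexes. By
relative GAGA \cite[Appendix~C]{AT}, projective morphisms to the germ
$(X,x)$, coherent sheaves on them, and their cohomology all come from
$\Spec\sO_{X,x}$. Applying this to a projective hyperresolution shows that
$X$ is DB at $x$ if and only if $\Spec\sO_{X,x}$ is DB.

We need the following theorem of Kov\'acs and Schwede.

\begin{theorem}[{\cite[Theorem~3.3]{KSa}, \cite[Theorem~3.2]{KSb}}]
\label{thm.KS}
If $(X,\Sigma)$ is a reduced pair of finite type over $\bC$, then the
Grothendieck dual of $\sI_\Sigma\to\DB{X,\Sigma}$ is injective on all
cohomology sheaves.
\end{theorem}

By extension of scalars and localization, this also holds for reduced pairs
essentially of finite type over $\bQ$.

Finally we fix terminology for normal crossings. Let $D=\sum D_j$ be a sum
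of effective Cartier divisors on a scheme $Y$. We call $(Y,D)$ an \emph{snc
pair} if each local ring $\sO_{Y,y}$ has the form $\sO/(z_1\cdots z_r)$,
where $z_1,\dots,z_s$ is part of a regular system of parameters of a
regular local ring $\sO$, $1\le r\le s$, and $z_{r+1},\dots,z_s$ define the
$D_j$ through $y$. If $Y$ is closed and nowhere dense in a regular scheme,
then it has local equations
\begin{equation}\label{eq.chart}
w_1=\dots=w_c=z_1\cdots z_r=0,
\end{equation}
where the $w_i$ and $z_1,\dots,z_s$ together form part of a regular system
of parameters.

Let $S$ be the sum of some of the $D_j$. A \emph{stratum} of $(Y,S)$ is an
irreducible component of an intersection of at least one component of $Y$
and any number of the $D_j\le S$. A stratum $T$ is regular. The union
$\partial T$ of the strata properly contained in $T$ is a simple normal
crossing divisor on $T$, and
\begin{equation}\label{eq.adj}
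\omega_Y(S)|_T\simeq\omega_T(\partial T).
\end{equation}
Unions of strata are locally defined by squarefree monomials in the $z_i$.
Hence the scheme-theoretic intersection of two of them is again a reduced
union of strata.

\section{Injectivity for quasi-excellent rings}\label{sec.approx}

Let $P=k[[x_1,\dots,x_n]]$, where $k$ is a field of characteristic zero. By
Popescu's theorem \cite{Pop}, $P$ is a filtered colimit of smooth
$\bQ$-algebras. Localizing them, we write
\[
P=\varinjlim P_\lambda,
\]
where the $P_\lambda$ are regular local rings essentially of finite type
over $\bQ$ and all maps are local. Any finite diagram of projective
$P$-schemes and coherent sheaves is the base change of a diagram over some
$P_\lambda$ \cite[\S8]{EGA}. We call the latter a \emph{model} and denote
it by a subscript $\lambda$. Models over larger indices are obtained by
base change.

\begin{lemma}\label{lem.models}
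Each of the following holds for $\lambda\gg0$.
\begin{itemize}
\item[(i)] If $\fa\subseteq P$ is a radical ideal, then
$P_\lambda/\fa_\lambda$ is reduced and
$(P_\lambda/\fa_\lambda)\otimes^L_{P_\lambda}P\simeq P/\fa$.
\item[(ii)] If $(Y,D)$ is an snc pair projective over $P$, then
$(Y_\lambda,D_\lambda)$ is an snc pair, and the models of its strata and of
their unions have the same monomial local equations as over $P$.
Furthermore, $Y_\lambda$ and $\Spec P$ are Tor-independent over
$P_\lambda$, and $\omega_{Y_\lambda}$ pulls back to $\omega_Y$.
\item[(iii)] If $Z$ is projective over $P$, then the natural map
\[
\RG(Z_\lambda,\DB{Z_\lambda})\otimes^L_{P_\lambda}P\to\RG(Z,\DB Z)
\]
is a quasi-isomorphism.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A finite free resolution of $P/\fa$ descends to a complex $F$ of finite
free $P_\lambda$-modules with $H_0(F)=P_\lambda/\fa_\lambda$. Since $P$ is
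complete, there is a Cohen factorization $P_\lambda\to P'\to P$
\cite[Theorem~1.1]{AFH}: the first map is flat and local with regular
closed fiber, and the second is surjective. Then $P'$ is regular, so
$P=P'/(y_1,\dots,y_e)$ for a regular sequence $y_1,\dots,y_e$.

Let $G$ be a bounded complex of finite free modules over a Noetherian local
ring, and let $y$ be a non-zero-divisor in the maximal ideal. If $G/yG$ has
homology only in degree $0$, then the long exact sequence and Nakayama's
lemma show that the same holds for $G$, and that $y$ is a non-zero-divisor
on $H_0(G)$. Applying this $e$ times, we find that $F\otimes P'$ resolves
$P'/\fa_\lambda P'$ and that $y_1,\dots,y_e$ is a regular sequence on this
ring. A Noetherian local ring which is reduced modulo a non-zero-divisor
$y$ in its maximal ideal is itself reduced, because its nilradical
$\mathfrak n$ satisfies $\mathfrak n=y\mathfrak n$. Thus
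$P'/\fa_\lambda P'$ is reduced. Both claims now follow from the faithful
flatness of $P_\lambda\to P'$.

(ii) Embed $Y$ as a nowhere dense subscheme of $\bP^N_P$. Cover it by
finitely many affine charts as in \eqref{eq.chart}, small enough that all
the strata are given by monomial equations and that, at each point of $Y$
in the chart, those $w_i$ and $z_i$ which vanish form part of a regular
system of parameters. The charts, the functions and the equations descend
to $P_\lambda$.

A closed point $y_\lambda\in Y_\lambda$ lies in the closed fiber, so it is
the image of a point $y\in Y$. Consider the maximal ideals at these points
of the two ambient projective spaces. Elements of $\fm_{y_\lambda}$ that
become linearly independent in $\fm_y/\fm_y^2$ are linearly independent in
$\fm_{y_\lambda}/\fm_{y_\lambda}^2$. So the model has the required local
description at every closed point, and hence everywhere. In particular
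$Y_\lambda$ is locally cut out by a regular sequence which stays regular on
$\bP^N_P$. The Koszul complex and the adjunction formula give the last two
claims.

(iii) We use induction on $\dim Z$. Nilpotent immersions descend to models,
so we may assume that $Z$ is reduced. If $Z$ is regular, then so is
$Z_\lambda$ by (ii), and the claim is Tor-independent base change for the
structure sheaf. In general, choose a projective resolution
$f:\widetilde Z\to Z$ that is an isomorphism outside a nowhere dense closed
subset $Z'$. For $\lambda\gg0$ the model $f_\lambda$ is an isomorphism
outside $Z'_\lambda$. The claim holds for $\widetilde Z$, and by induction
for $Z'$ and $f^{-1}Z'$. It follows for $Z$ from Lemma
\ref{lem.basic}(iii), applied to $f$ and to $f_\lambda$.
\end{proof}

We state the extension of Theorem \ref{thm.KS} in its Matlis dual form,
which does not require a dualizing complex.

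\begin{theorem}\label{thm.inj}
Let $(R,\fm)$ be a quasi-excellent local $\bQ$-algebra and $(X,\Sigma)$ a
reduced pair with $X=\Spec R$. Then
\[
H^i_\fm(\sI_\Sigma)\to H^i_\fm(\DB{X,\Sigma})
\]
is surjective for every $i$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem.basic}(iv) we may assume that $R$ is complete. Write
$R=P/\fa$ and $\sI_\Sigma=\fb/\fa$ with radical ideals $\fa\subseteq\fb$.
For $\lambda\gg0$ the model $(X_\lambda,\Sigma_\lambda)$ is a reduced pair,
and
\[
u_\lambda:\fb_\lambda/\fa_\lambda\to\DB{X_\lambda,\Sigma_\lambda}
\]
is a map of perfect complexes over $P_\lambda$. By Lemma
\ref{lem.models}(i) and (iii), its derived base change to $P$ is the
natural map $u:\sI_\Sigma\to\DB{X,\Sigma}$.

Fix such a $\lambda$ and let $\mu\ge\lambda$. The comparison map
$u_\lambda\otimes^LP_\mu\to u_\mu$ becomes an isomorphism over $P$. It is
therefore an isomorphism, because a nonzero perfect complex stays nonzero
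under a local homomorphism. Write $(-)^\vee$ for the dual of a perfect
complex. Then
\[
h^j(u^\vee)=\varinjlim_\mu h^j(u_\lambda^\vee\otimes^LP_\mu)
=\varinjlim_\mu h^j(u_\mu^\vee).
\]
Since $P_\mu$ is regular, $u_\mu^\vee$ is the Grothendieck dual of $u_\mu$
up to a shift. So each $h^j(u_\mu^\vee)$ is injective by Theorem
\ref{thm.KS}, and hence so is $h^j(u^\vee)$. Local duality over $P$
finishes the proof.
\end{proof}

This gives the following criterion. It goes back to Kov\'acs
\cite{Kov99,Kov11} for varieties, and was obtained for Noetherian
$\bQ$-algebras by another method in \cite{GM}.

\begin{corollary}\label{cor.criterion}
In the setting of Theorem \ref{thm.inj}, suppose that some composition
$\sI_\Sigma\to\DB{X,\Sigma}\to C$ is injective on $H^i_\fm$ for all $i$.
Then $(X,\Sigma)$ is a DB pair.
\end{corollary}

\begin{proof}
The first map is bijective on all $H^i_\fm$. Its cone has bounded coherent
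cohomology and no local cohomology, so it is zero.
\end{proof}

The deformation theorem \cite[Theorem~4.1]{KSa} also extends, with the same
argument in dual form.

\begin{corollary}
Let $(R,\fm)$ be a quasi-excellent local $\bQ$-algebra and $f\in\fm$ a
non-zero-divisor. If $R/f$ is DB, then so is $R$.
\end{corollary}

\begin{proof}
The ring $R$ is reduced. Let $C$ be the cone of $R\to\DB R$. The
isomorphism $R/f\to\DB{R/f}$ factors through $\DB R\otimes^LR/f$, so the
map $C\otimes^LR/f\to(R/f)[1]$ is zero. Hence the composition
\[
H^{i-1}_\fm(C\otimes^LR/f)\to H^i_\fm(C)\to H^{i+1}_\fm(R)
\]
is zero. Its second map is injective by Theorem \ref{thm.inj}. Thus $f$ is
injective on the $f$-power torsion module $H^i_\fm(C)$ for every $i$, and
$C=0$.
\end{proof}

\section{The key splitting}

Throughout this section $(Y,D)$ is an snc pair, projective over one of the
rings $P$ or $P_\lambda$ of Section \ref{sec.approx}, and $S$ is the sum of
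some of the $D_j$. We fix a line bundle $\sL$ with
\begin{equation}\label{eq.L}
\sL=K_Y+S+\Theta\quad\text{in }\Pic(Y)\otimes\bQ,
\end{equation}
where $\Theta=\sum\theta_jD_j$ involves only the remaining $D_j$ and
$\theta_j\in[0,1)\cap\bQ$. We also fix a union $Y'$ of strata of $(Y,S)$,
possibly empty, and a disjoint union of strata $T$ with
$T\cap Y'=\partial T$. Setting $Y''=Y'\cup T$, we have an exact sequence
\[
0\to\sI_{Y''}\to\sI_{Y'}\to\sO_T(-\partial T)\to0.
\]
It induces a map
\[
v:\ Q:=\frac{H^0(Y,\sI_{Y'}\otimes\sL)}{H^0(Y,\sI_{Y''}\otimes\sL)}
\longrightarrow\RG\bigl(T,\sL|_T(-\partial T)\bigr).
\]

\begin{proposition}\label{prop.split}
If the base ring is $P_\lambda$, then $v$ has a left inverse in the derived
category of $P_\lambda$-modules.
\end{proposition}

\begin{proof}
We spread the data out over a smooth affine $\bQ$-scheme with trivial
canonical bundle. The existence of a left inverse is the surjectivity of
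$\Hom(v,Q)$, which can be tested after extending scalars to $\bC$. So we
may assume that we have a projective morphism $\pi:Y\to U$ to a smooth
affine complex variety. We may also assume that $Y$ has pure dimension $n$.

\smallskip
\emph{Step 1: reduction to $\sL=\omega_Y(S)$.} Let $\tau:\widetilde Y\to Y$
be a finite flat cover by an snc pair, such that the scheme-theoretic
preimage of each stratum of $(Y,S)$ is a disjoint union of strata of
$(\widetilde Y,\tau^*S)$. Suppose that $\sL$ is a direct summand of
$\tau_*\widetilde\sL$. By the projection formula, $v$ is then a direct
summand of the map attached to $\widetilde\sL$, $\tau^{-1}Y'$ and
$\tau^{-1}T$. So it suffices to treat the latter.

Write $\sL=\omega_Y(S)\otimes\sN$. Since $\omega_Y$ is a direct summand of
$\tau_*\omega_{\widetilde Y}$, one possible choice is always
$\widetilde\sL=\omega_{\widetilde Y}(\tau^*S)\otimes\tau^*\sN$.

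Suppose that $\theta_j=a/m$ with $0<a<m$. After a Bloch--Gieseker cover we
may assume that $\sO_Y(D_j)\simeq\sG^{m}$ for a line bundle $\sG$; see
\cite[Theorem~4.1.10]{Laz}. This cover is built by pulling back general
translates of $m$-th power maps of projective spaces. Kleiman
transversality, applied to all strata of $(Y,D)$, shows that it is of the
above type. Next let $\tau$ be the cyclic cover of degree $m$ branched
along $D_j$. It replaces one coordinate by its $m$-th root, so it is also
of the above type, and
$\tau_*\omega_{\widetilde Y}=\bigoplus_{i=0}^{m-1}\omega_Y\otimes\sG^i$. We
may therefore take
\[
\widetilde\sL=\omega_{\widetilde Y}(\tau^*S)\otimes
\tau^*(\sN\otimes\sG^{-a}).
\]
This removes $D_j$ from $\Theta$. Repeating the process we reach
$\Theta=0$. Then $\sN$ is torsion, and an \'etale cover makes it trivial.

\smallskip
\emph{Step 2: the ideals of strata as Hodge modules.} We use Saito's theory
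\cite{Sai88,Sai90}, with right $\mathscr D$-modules. Let
$\iota:Y\setminus S\to Y$ be the inclusion, and let $\cM$ be the dual of
$\iota_!\bQ^H_{Y\setminus S}[n]$. This is the mixed Hodge module used by
Fujino, Fujisawa and Saito \cite{FFS}. It satisfies $F_p\cM=0$ for $p<0$
and $F_0\cM=\omega_Y(S)$. In a chart \eqref{eq.chart}, put $V=(w=0)$. On
$V$ we have
\[
\cM=\omega_V[(z_1\cdots z_s)^{-1}]\big/
\omega_V[(z_{r+1}\cdots z_s)^{-1}],
\]
and $F_0\cM$ is the image of the forms with simple poles.

For a union of strata $i:Z\hookrightarrow Y$, define the mixed Hodge module
\[
\cM_Z=\ker(\cM\to i_*\mathcal H^0i^*\cM).
\]
Thus $\cM/\cM_Z$ is the largest quotient of $\cM$ supported on $Z$. We
compute $\cM_Z$ near the origin of a chart. The strata there are the sets
$T_K=(z_i=0,\ i\in K)$, where $K\subseteq\{1,\dots,s\}$ meets
$\{1,\dots,r\}$. Put $z_K=\prod_{i\in K}z_i$. The $\mathscr D$-module $\cM$
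has exactly one composition factor with support $T_K$ for each $K$, and no
others. The image of $\omega_V[z_K^{-1}]$ contains exactly the factors
indexed by subsets of $K$. Hence the image of
\[
\sum_{T_K\not\subseteq Z}\omega_V[z_K^{-1}]
\]
contains exactly the factors not supported on $Z$, so it equals $\cM_Z$.
Comparing Laurent monomials, we see that $F_0\cM_Z=\cM_Z\cap F_0\cM$ is the
image of $\sum_{T_K\not\subseteq Z}z_K^{-1}\omega_V$. On the other hand,
the monomial $z_1\cdots z_s/z_K$ vanishes on $Z$ if and only if
$T_K\not\subseteq Z$, and these monomials generate $\sI_Z\subseteq\sO_Y$.
Therefore
\begin{equation}\label{eq.F0}
F_0\cM_Z=\sI_Z\otimes\omega_Y(S).
\end{equation}

\smallskip
\emph{Step 3: the splitting.} Let $\overline\cM=\cM_{Y'}/\cM_{Y''}$. By
Step 2 it has one composition factor for each component of $T$. These
components are disjoint, so $\overline\cM$ is a direct sum of simple, hence
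pure, Hodge modules. Morphisms of mixed Hodge modules are strict, so the
functor $F_0$ is exact. By \eqref{eq.F0} and \eqref{eq.adj},
\[
F_0\overline\cM=\omega_Y(S)|_T(-\partial T)\simeq\omega_T.
\]
Since $\pi$ is projective, $\mathcal H^0\pi_*\overline\cM$ is a direct sum
of polarizable pure Hodge modules, and so it is semisimple. Hence the image
of
\[
\mathcal H^0\pi_*\cM_{Y'}\to\mathcal H^0\pi_*\overline\cM
\]
is a direct summand of the target. By strictness of direct images,
$F_0\mathcal H^0\pi_*=\pi_*F_0$ on mixed Hodge modules with $F_{-1}=0$.
Applying $F_0$, we conclude that the image $Q$ of
\[
\pi_*\bigl(\sI_{Y'}\otimes\omega_Y(S)\bigr)\to\pi_*\omega_T
\]
is a direct summand of $\pi_*\omega_T$. Finally,
$R\pi_*\omega_T\simeq\bigoplus_iR^i\pi_*\omega_T[-i]$ by Koll\'ar's theorem
\cite[Theorem~3.1]{Kol86}, so $\pi_*\omega_T\to R\pi_*\omega_T$ has a left
inverse as well.
\end{proof}

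The left inverses need not be compatible as $\lambda$ varies, but the
following consequence survives in the limit.

\begin{corollary}\label{cor.pure}
If the base ring is $P$, with maximal ideal $\fm$, then $H^i_\fm(v)$ is
injective for every $i$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem.models}(ii), the data and the relation \eqref{eq.L}
descend to data of the same kind over $P_\lambda$ for $\lambda\gg0$. We may
assume that the variables $x_1,\dots,x_n$ of $P$ lift to $P_\lambda$.
Compute $\RG$ with the \v Cech complex of a fixed affine cover of a model.
Sections commute with filtered colimits of base rings, so $v$ is the
colimit of the maps of complexes $v_\lambda$. Computing local cohomology
with the \v Cech complex on $x_1,\dots,x_n$, we get
\[
H^i_\fm(v)=\varinjlim H^i_{(x_1,\dots,x_n)}(v_\lambda).
\]
Each map on the right is injective by Proposition \ref{prop.split}.
\end{proof}

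\section{Unions of log canonical centers}

We first prove part (i) of the Main Theorem in a form that also applies to
non-normal spaces.

\begin{theorem}\label{thm.main}
Let $(R,\fm)$ be an excellent local $\bQ$-algebra with a dualizing complex,
$(Y,D)$ an snc pair, and $\pi:Y\to\Spec R$ a projective morphism. Let
$B=\sum b_jD_j$ with real coefficients $b_j\le1$, and set
\[
S=\sum_{b_j=1}D_j,\qquad A=-\sum_{b_j<1}\lfloor b_j\rfloor D_j.
\]
Assume that $K_Y+B=0$ in $\Pic(Y)\otimes\bR$, and that the natural map
$R\to H^0(Y,\sO_Y(A))$ is an isomorphism. Then the image of every union of
strata of $(Y,S)$ is DB. In particular, $R$ is DB.
\end{theorem}

\begin{proof}
The map $R\to\widehat R$ is regular and faithfully flat. So we may assume
that $R$ is complete, and hence a quotient of a power series ring $P$. The
condition $K_Y+B=0$ is a system of linear equations over $\bQ$ in the
$b_j$. We may thus replace the irrational $b_j$ by nearby rational numbers
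without changing $S$ or $A$. Now $\sL=\sO_Y(A)$ satisfies \eqref{eq.L},
with $\Theta$ the fractional part of $B$.

Let $Z$ be a union of strata. The effective divisor $A$ contains no stratum
of $(Y,S)$, and $Z$ is reduced. So the section of $\sL$ defined by $f\in R$
vanishes on $Z$ if and only if $f$ vanishes on $\pi(Z)$. Since every
section of $\sL$ comes from $R$, this says that
\begin{equation}\label{eq.ideal}
H^0(Y,\sI_Z\otimes\sL)=\sI_{\pi(Z)}.
\end{equation}
Taking $Z=Y$, we see that $R$ is reduced and $\pi$ is surjective.

Let $Y''$ be a nonempty union of strata. We prove that $W''=\pi(Y'')$ is DB
by induction on the number of strata contained in $Y''$. Choose a maximal
one, $T$, and let $Y'$ be the union of all the others. Then
$T\cap Y'=\partial T$, and $W'=\pi(Y')$ is empty or DB. By
\eqref{eq.ideal}, the module $Q$ of the previous section is the ideal of
$W'$ in $W''$. The morphism of pairs $(T,\partial T)\to(W'',W')$ and the
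inclusion $\sO_Y\subseteq\sL$ give maps
\[
Q\to\DB{W'',W'}\to\RG(T,\DB{T,\partial T})
\simeq\RG\bigl(T,\sO_T(-\partial T)\bigr)
\to\RG\bigl(T,\sL|_T(-\partial T)\bigr).
\]
The composition agrees with $v$ on $h^0$. A map from a module to a complex
without negative cohomology is determined by its effect on $h^0$, so the
composition is $v$. By Corollaries \ref{cor.pure} and \ref{cor.criterion},
$(W'',W')$ is a DB pair. Hence $W''$ is DB.
\end{proof}

\begin{corollary}\label{cor.lc}
Let $X$ be a normal complex analytic space or a normal excellent
$\bQ$-scheme with a dualizing complex. Let $\Delta$ be an effective
$\bR$-divisor such that $(X,\Delta)$ is log canonical. Then $X$ and every
union of log canonical centers of $(X,\Delta)$ are DB.
\end{corollary}

\begin{proof}
Fix $x\in X$. Choose a projective log resolution $\pi:Y\to X$ near $x$, and
regard it as a scheme over $R=\sO_{X,x}$. Write
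$K_Y+B=\pi^*(K_X+\Delta)$. The coefficients of $B$ are at most $1$, and
$K_Y+B=0$ in $\Pic(Y)\otimes\bR$ because $R$ is local. The divisor $A$ is
effective and exceptional, so $H^0(Y,\sO_Y(A))=R$. The log canonical
centers are images of strata of $(Y,S)$. Now apply Theorem \ref{thm.main}.
\end{proof}

\begin{corollary}\label{cor.slc}
A complex analytic space underlying a semi-log canonical or quasi-log
canonical pair is DB, and so is every union of its semi-log canonical,
respectively quasi-log canonical, centers.
\end{corollary}

\begin{proof}
By definition \cite[Definition~1.1]{Fujino}, a quasi-log canonical
structure provides, over each local ring, a morphism as in Theorem
\ref{thm.main}, and its centers are images of strata. By
\cite[Theorem~10.1]{Fujino}, a semi-log canonical pair locally has a
quasi-log canonical structure with the same centers.
\end{proof}

Recall that a compact complex variety is in Fujiki's class $\mathcal C$ if
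it is bimeromorphic to a compact K\"ahler manifold. The argument of Du~Bois
and Jarraud \cite{DJ} now applies to such spaces.

\begin{corollary}\label{cor.family}
Let $f:X\to C$ be a proper flat morphism from a complex analytic space to a
smooth curve, and let $0\in C$. Suppose that $(X_0,\Delta_0)$ is semi-log
canonical for some $\Delta_0$, and that the components of $X_0$ are in
class $\mathcal C$. Then near $0$ the sheaves $R^if_*\sO_X$ are locally
free and the numbers $h^i(X_t,\sO_{X_t})$ are constant.
\end{corollary}

\begin{proof}
The terms of a hyperresolution of $X_0$ can be chosen in class
$\mathcal C$. So Hodge theory applies \cite{Fujiki}, and
$H^i(X_0,\bC)\to\mathbb H^i(X_0,\DB{X_0})$ is surjective. By Corollary
\ref{cor.slc} the target is $H^i(X_0,\sO_{X_0})$. The surjection factors
through the cohomology of every infinitesimal neighborhood of $X_0$. By
Grauert's comparison theorem, $(R^if_*\sO_X)_0\to H^i(X_0,\sO_{X_0})$ is
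surjective for every $i$. The claim follows from cohomology and base
change.
\end{proof}

\section{Application to plurisubharmonic functions}

In this section $X$ is a normal complex analytic space, $\Delta$ is an
effective $\bQ$-divisor with $K_X+\Delta$ $\bQ$-Cartier, and $\varphi$ is a
quasi-psh function that is not identically $-\infty$ on any component of
$X$. Our statements are local and are unaffected by adding a bounded
function to $\varphi$. So we may assume that $\varphi$ is psh and
$\varphi\le0$. For a coherent ideal $\fa$ with local generators $f_i$ we
write $|\fa|=(\sum|f_i|^2)^{1/2}$.

A local generator $\sigma$ of $\sO_X(m(K_X+\Delta))$ defines a measure
$\mu=|\sigma|^{2/m}$ on the smooth locus of $X$. It fails to be locally
finite exactly along the non-klt locus $N=\Nklt(X,\Delta)$. The
\emph{multiplier ideal} $\cJ(X,\Delta,\varphi)$ consists of the holomorphic
germs $f$ for which $|f|^2e^{-2\varphi}\mu$ is locally integrable.

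\begin{definition}
The triple $(X,\Delta,\varphi)$ is \emph{log canonical} if $(X,\Delta)$ is
log canonical and $|\sI_N|^{2\varepsilon}e^{-2c\varphi}\mu$ is locally
integrable for all $\varepsilon>0$ and $0\le c<1$. In that case, an
irreducible closed analytic subset $W$ is a \emph{log canonical center} if
\[
\inf_E\bigl(A_{X,\Delta}(E)-\ord_E\varphi\bigr)=0.
\]
Here $E$ runs over the prime divisors over $X$ with center $W$,
$A_{X,\Delta}(E)$ is the log discrepancy, and $\ord_E\varphi$ is the
generic Lelong number along $E$.
\end{definition}

When $X$ is smooth and $\Delta=0$, these are the definitions of
\cite[Section~1]{KiK}. It is convenient to work with the following weaker
condition on $W$.

\begin{definition}
A nowhere dense closed analytic subset $W$ is \emph{critical} if, for every
$x\in W$ and $\delta>0$, there are a number $0\le c<1$ and a neighborhood
$U$ of $x$ such that $|\sI_W|^{-2\delta}e^{-2c\varphi}\mu$ is not locally
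integrable at any point of $W\cap U$.
\end{definition}

The set $N$ is critical, and so is every locally finite union of critical
sets.

We use two analytic results. The first is strong openness \cite{GZ}, in the
following form obtained from H\"older's inequality: if $u$ and $u'$ are psh
functions on a manifold, then $\cJ(u)=\cJ(u+\eta u')$ near any compact set
for all small $\eta>0$. The second is Nadel vanishing
\cite[Theorem~5.11]{Dem}: if $Y$ is a weakly pseudoconvex K\"ahler manifold
and $h$ is a singular metric on a line bundle $\sG$ whose curvature
dominates a K\"ahler form, then
$H^i(Y,\omega_Y\otimes\sG\otimes\cJ(h))=0$ for $i>0$.

To apply them, shrink $X$ so that it is Stein and $K_X+\Delta\sim_\bQ0$.
Choose a log resolution $\pi:Y\to X$ which is the blow-up of an ideal
$\fc$, and write $K_Y+B=\pi^*(K_X+\Delta)$. For a divisor $G$ on $Y$, let
$s_G$ denote a local equation. Then $\pi^*\mu$ is locally comparable to
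$|s_B|^{-2}$ times a smooth volume form. For a psh function $\psi$ on $X$,
let $\cJ_Y(\psi)$ be the sheaf of meromorphic germs $g$ on $Y$ for which
$|g|^2\pi^*(e^{-2\psi}\mu)$ is locally integrable. Thus
\begin{equation}\label{eq.JY}
\cJ_Y(\psi)=\sO_Y(-\lfloor B\rfloor)\otimes
\cJ\bigl(\psi\circ\pi+\log|s_{\{B\}}|\bigr).
\end{equation}
This sheaf is coherent. Since $X$ is normal and the negative part of $B$ is
exceptional, $\pi_*\cJ_Y(\psi)=\cJ(X,\Delta,\psi)$. In particular, strong
openness holds for the ideals $\cJ(X,\Delta,\psi)$.

\begin{lemma}\label{lem.nadel}
$R^i\pi_*\cJ_Y(\psi)=0$ for $i>0$.
\end{lemma}

\begin{proof}
Let $\rho$ be a smooth strictly psh function on $X$. After shrinking $X$,
strong openness allows us to replace $\psi$ by
$\psi+\eta(\log|\fc|+\rho)$ for small $\eta>0$. Then
$dd^c(\psi\circ\pi)$ dominates a K\"ahler form on $Y$. Since
$-\lfloor B\rfloor-K_Y\sim_\bQ\{B\}$, the corresponding line bundle has a
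singular metric with curvature current $[\{B\}]$. Multiply this metric by
$e^{-2\psi\circ\pi}$. By \eqref{eq.JY}, Nadel vanishing over the Stein open
subsets of $X$ gives the claim.
\end{proof}

\begin{lemma}\label{lem.critical}
Suppose that $(X,\Delta,\varphi)$ is log canonical.
\begin{itemize}
\item[(i)] Every log canonical center is critical.
\item[(ii)] The ideal $\cJ(X,\Delta,\varphi)$ is radical, and its zero set
$Z$ is critical and contains $N$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $W$ be a center and $\delta>0$. Choose $E$ with center $W$ and
$A_{X,\Delta}(E)-\ord_E\varphi<\delta$. For $c<1$ close to $1$ we have
\[
A_{X,\Delta}(E)\le c\ord_E\varphi+\delta\ord_E\sI_W.
\]
Near a general point of $E$, the pullback of
$|\sI_W|^{-2\delta}e^{-2c\varphi}\mu$ then has density at least a constant
times $|s_E|^{-2}$. So this measure is not locally integrable at any point
of $W$.

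(ii) We have $N\subseteq Z$ because $\varphi\le0$. Fix $x\in Z$. For $y$
near $x$, consider
\[
\Lambda_y=\bigl\{(a,c)\in\bR^2:\ |\sI_Z|^{2a}e^{-2c\varphi}\mu
\text{ is integrable near }y\bigr\}.
\]
This set is convex by H\"older's inequality. By the Nullstellensatz and
strong openness, there are $M,\eta>0$ with $(M,1+\eta)\in\Lambda_y$ for all
$y$ near $x$. Since $\sI_Z\subseteq\sI_N$, log canonicity gives
$(\varepsilon,c)\in\Lambda_y$ for all $\varepsilon>0$ and $0\le c<1$. For
$(\varepsilon,c)$ close to $(0,1)$, the segment joining these two points
contains a point $(a,1)$ with $a\le1$. Hence
$\sI_Z\subseteq\cJ(X,\Delta,\varphi)$, and the two ideals are equal.

It suffices to check criticality for small $\delta>0$. Put
$c=1-\eta\delta/M$. The point $(0,1)$ lies on the segment from
$(-\delta,c)$ to $(M,1+\eta)$. If $y\in Z$, then $(0,1)\notin\Lambda_y$,
and therefore $(-\delta,c)\notin\Lambda_y$.
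\end{proof}

The factorization through a multiplier ideal in the next proof follows the
one used for divisors by Schwede \cite{Sch07}.

\begin{theorem}\label{thm.psh}
If $(X,\Delta,\varphi)$ is log canonical, then every critical set $W$
containing $N$ is DB.
\end{theorem}

\begin{proof}
We work near a point $x\in W$. Choose $\pi:Y\to X$ as above so that, in
addition, $\sI_W\cdot\sO_Y=\sO_Y(-G)$ and $E=G_{\rm red}$ is a simple
normal crossing divisor. Fix $\delta>0$ with $2\delta G\le E$. Take $c$ as
in the definition of a critical set, shrink $X$ accordingly, and put
\[
\psi=c\varphi+\delta\log|\sI_W|.
\]
Every germ in $\cJ(X,\Delta,\psi)$ vanishes on $W$, by the choice of $c$.
On the other hand, $2\delta G\le E$ and $\sI_W\subseteq\sI_N$ give, locally
on $Y$,
\[
|s_E|^2e^{-2\psi}\le C\,|\sI_W|^{2\delta}e^{-2c\varphi}
\le C'\,|\sI_N|^{2\delta}e^{-2c\varphi}.
\]
The right side is locally integrable against $\pi^*\mu$. Thus
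$\sO_Y(-E)\subseteq\cJ_Y(\psi)$, and pushing forward shows that
$\cJ(X,\Delta,\psi)=\sI_W$. By Lemma \ref{lem.nadel} we obtain, over
$\sO_{X,x}$, a factorization of the identity
\[
\sI_W\to\DB{X,W}\to R\pi_*\sO_Y(-E)\to R\pi_*\cJ_Y(\psi)\simeq\sI_W.
\]
So $(X,W)$ is a DB pair by Corollary \ref{cor.criterion}. Since $X$ is DB
by Corollary \ref{cor.lc}, so is $W$.
\end{proof}

\begin{corollary}\label{cor.psh}
Let $(X,\Delta,\varphi)$ be log canonical. Then $\cJ(X,\Delta,\varphi)$
defines a reduced DB subspace. If $W$ is a locally finite union of log
canonical centers of $(X,\Delta,\varphi)$, then $W\cup\Nklt(X,\Delta)$ is
DB. In particular, $W$ is DB when $(X,\Delta)$ is klt.
\end{corollary}

\begin{proof}
Combine Lemma \ref{lem.critical} with Theorem \ref{thm.psh}.
\end{proof}

\begin{remark}
The case where $X$ is smooth and $\Delta=0$ is the statement predicted in
\cite[Remark~1.7]{KiK}. If $(X,\Delta)$ is not klt and $\varphi$ is an
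arbitrary psh function, our proof does not decide whether $W$ is DB without
adding $\Nklt(X,\Delta)$.
\end{remark}

\end{document}
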